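\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\KL}{D_{\mathrm{KL}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Gaussian feasibility problems: extremality of half-spaces\\ and the universal threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Perceptron storage, random discrepancy and projection pursuit all ask whether a Gaussian matrix maps some point of a set $T$ of unit vectors in $\R^n$ into a target set $A$. Thresholds are known for a number of structured targets. We determine how large the Gaussian measure of $A$ must be to force a solution when nothing else is known about $A$, not even its dimension. The answer is $\exp\{-(\frac12+o(1))w(T)^2\}$, where $w(T)$ is the Gaussian width, for every $T$ whose width exceeds all powers of $\log n$. For all other sets of large width, we find the exponent up to an absolute constant. Half-spaces are thus asymptotically the hardest targets, and they also have the fewest solutions. For the hypercube, every Borel set of measure $e^{-(1/\pi-\eps)n}$ is hit with high probability. Hence the first moment exponent of a binary perceptron with an arbitrary constraint set is wrong by at most the factor $\pi\log2$, which is optimal. As an application, we find the largest Kullback--Leibler ball all of whose members arise as projections of a Gaussian point cloud.
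\end{abstract}

\section{Introduction}

A \textit{Gaussian feasibility problem} consists of a compact set $T\subseteq S^{n-1}$ of configurations, a Borel set $A\subseteq\R^m$ called the target, and an $m\times n$ matrix $G$ with independent standard normal entries. A \textit{solution} is a point $t\in T$ such that
\begin{equation}\label{e:problem}
Gt\in A.
\end{equation}
Each configuration is a solution with probability $\gamma(A)$, where $\gamma$ is the standard Gaussian measure. The easiest target to analyze is a half-space $\{x_1\geq a\}$, of measure $\Phi(-a)$. It is typically hit when $a$ is below the \textit{Gaussian width}
\[
w(T)=\E\sup_{t\in T}g\cdot t,\qquad g\sim\mathcal N(0,I_n),
\]
and missed when $a$ is above it. We show that, to leading order, no target of the same measure is harder to hit. The target may live in any dimension, and it need not have convexity, symmetry, product structure or regularity of any kind.

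Many random optimization problems have the form \eqref{e:problem}. When $T$ is the normalized hypercube $Q_n=\{\pm n^{-1/2}\}^n$, a short interval gives number partitioning (Karmarkar et al.\ (1986)), a small cube gives vector balancing (Turner et al.\ (2020)), and an operator norm ball gives matrix discrepancy (Maillard (2025)). A product $A=U^m$ gives the binary perceptron with activation set $U$, or the spherical perceptron if $T=S^{n-1}$. A target defined through the empirical distribution of the coordinates gives the null model of projection pursuit (Diaconis and Freedman (1984), Bickel et al.\ (2018), Montanari and Zhou (2022)). Altschuler (2023) studied the general framework and proved concentration of the distance to feasibility under symmetry assumptions.

In such problems a union bound rules out solutions when $\gamma(A)$ is very small, and the hard part is to prove existence. The second moment method does this for the symmetric binary perceptron (Aubin et al.\ (2019), Perkins and Xu (2021), Abbe et al.\ (2021)), but it fails at every positive density $m/n$ when $U$ is not centered. For $U=[0,\infty)$, the capacity was determined by Ding and Sun (2019) and Huang (2024), under numerical conditions whose verification is the subject of Shmalo (2026). Bolthausen et al.\ (2022) treated a broad class of activations at small densities, with a range that depends on the activation. Recent preprints give variational formulas for the free energy of binary and spherical perceptrons with a fixed bounded or smooth potential (OpenAI (2026a, 2026b), Chen and Mourrat (2026)). These results are precise for the models they cover, and they rely on the product form of the constraint. For convex spherical problems one can instead combine duality with the comparison inequality of Gordon (1988).

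This leaves the question of what the number $\gamma(A)$ implies by itself. It is a Gaussian counterpart of the expectation threshold problem for random discrete structures (Kahn and Kalai (2007), Park and Pham (2024)): how far from the truth can the first moment be? We have not seen it formulated for a general $T$, and to our knowledge the answer was unknown for both the hypercube and the sphere. The closest result is the noise stability theorem of Neeman (2014), which extends those of Borell (1985) and Isaksson and Mossel (2012). It implies that half-spaces are exactly the hardest targets if all inner products in $T$ are nonnegative. Without that hypothesis the exact statement is false (Remark \ref{r:negative}). Passing to a positively correlated subset loses width. Freezing half of the coordinates of $Q_n$, for example, gives the sufficient condition $\gamma(A)\geq e^{-(1/(4\pi)-\eps)n}$, and a cap of angular radius $\pi/4$ gives $e^{-(1/4-\eps)n}$ for the sphere.

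We remove the sign condition in two ways. Theorem \ref{t:compare} is an exact comparison inequality that applies to every $T$. It determines the threshold exponent up to an absolute constant, and it gives the optimal constant $1/2$ for the sphere. Our main result, Theorem \ref{t:main}, states that
\[
\gamma(A)\geq\Phi\big(-(1-\eps)w(T)\big)
\quad\Longrightarrow\quad
\P(GT\cap A=\emptyset)\leq\frac{C_\eps\log^3(2n)}{w(T)^{c_\eps}}.
\]
For the hypercube this gives the optimal constant $1/\pi$. It also implies that half-spaces asymptotically minimize the number of solutions (Corollary \ref{c:count}).

The proof reveals $G$ as the endpoint of a matrix Brownian motion and follows the conditional probability that each configuration is a solution. This builds on the approaches to Borell's theorem of Eldan (2015) and Mossel and Neeman (2015). Negative inner products create a drift of the wrong sign. We make it polynomially small with a quantitative form of the positivity principle for spin glasses (Talagrand (2003), Panchenko (2007)). This is not enough, since a Borel target can have structure at infinitely many scales and the drift is paid on each of them. The remaining step is to compare the expected number of solutions at consecutive scales. If that number is large and does not fall to about its square root from one scale to the next, then a solution exists with high probability. Here we use the local stability of Gaussian polynomials (Kane (2014), Kelley and Meka (2022)). Such a pair of scales must occur among the first $O(\log n)$, so the finer structure of the target never has to be examined.

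Section \ref{s:prelim} collects standard Gaussian facts and introduces the martingales. The results are stated in Section \ref{s:main}: the general theory in Section \ref{s:general}, the hypercube and the sphere in Section \ref{s:cube}, and projection pursuit in Section \ref{s:pp}. Section \ref{s:conclusion} lists what remains open. The Appendix contains the proofs.

\section{Preliminaries}\label{s:prelim}

\subsection{Basic Gaussian facts}

We write $\Phi$ and $\varphi$ for the standard normal distribution function and density, $|\cdot|$ for the Euclidean norm of a vector or tensor, and $\rho_{tu}=t\cdot u$. A set is $\delta$-separated if its distinct points are at distance at least $\delta$. The event $\{GT\cap A\neq\emptyset\}$ is analytic, hence measurable for the completed law of $G$. In any case, our proofs find solutions in finite subsets of $T$.

We use the following standard results. For the first three, see Vershynin (2018), Chapters 5, 7 and 8. The third is a consequence of the majorizing measure theorem of Talagrand (1987).
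\begin{itemize}
\item[$(G1)$] If $(\xi_t)$ is a bounded centered Gaussian process with variances at most $1$, then $\P(\pm(\sup\xi-\E\sup\xi)\geq x)\leq e^{-x^2/2}$ for $x\geq0$.
\item[$(G2)$] (Sudakov) A $\delta$-separated subset of $T$ has at most $\exp\{Cw(T)^2/\delta^2\}$ points, with $C$ absolute.
\item[$(G3)$] Let $\xi$ be a centered Gaussian process on a finite set. If a process $Y$ satisfies $\P(|Y_t-Y_u|>x)\leq2\exp\{-x^2/(2\E(\xi_t-\xi_u)^2)\}$ for all $t,u$ and $x>0$, then $\E\max_{t,u}|Y_t-Y_u|\leq C\,\E\max\xi$, with $C$ absolute.
\item[$(G4)$] Let $f,h\in L^2(\R^m,\gamma)$ lie in the Hermite subspaces of degrees $k$ and $l$. For unit vectors $t,u$, we have $\E f(Gt)h(Gu)=\one_{\{k=l\}}\rho_{tu}^k\int fh\,d\gamma$. Also, a polynomial $p$ of a standard Gaussian vector $Y$ satisfies $\Var p(Y)=\sum_{k\geq1}|\E\nabla^kp(Y)|^2/k!$.
\end{itemize}

\subsection{Solution martingales}\label{s:mart}

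Let $T$ be finite, and allow each $t\in T$ its own Borel target $A_t\subseteq\R^m$, with $0<\gamma(A_t)<1$. Let $\{W(s)\}_{0\leq s\leq1}$ be an $m\times n$ matrix of independent standard Brownian motions with filtration $\F_s$, and take $G=W(1)$. Set
\begin{equation}\label{e:MZS}
M_t(s)=\P(Gt\in A_t\,|\,\F_s),\qquad Z_t(s)=\Phi^{-1}(M_t(s)),\qquad S(s)=\sum_{t\in T}M_t(s).
\end{equation}
Thus $S(1)$ is the number of solutions and $S(s)$ is its conditional mean.

For $s<1$ we have $M_t(s)=f_t(s,W(s)t)$, where $f_t(s,x)=\gamma(B)$ and $B=(A_t-x)/\sqrt{1-s}$. The function $f_t$ is smooth and takes values in $(0,1)$. Among sets of given Gaussian measure, a half-space maximizes the integral of a linear function. So, for any unit vector $e$,
\[
e\cdot\nabla_xf_t=\frac1{\sqrt{1-s}}\int_Be\cdot y\,\gamma(dy)\leq\frac{\varphi(\Phi^{-1}(f_t))}{\sqrt{1-s}}.
\]
Hence $V_t(s)=\nabla_x(\Phi^{-1}\circ f_t)(s,W(s)t)$ obeys the bound of Bakry and Ledoux (1996),
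\begin{equation}\label{e:V}
|V_t(s)|^2\leq\frac1{1-s}.
\end{equation}
Since $dM_t=\varphi(Z_t)\,V_t\cdot(dW\,t)$, It\^o's formula gives, as in Eldan (2015),
\begin{equation}\label{e:sde}
dZ_t=V_t\cdot(dW\,t)+\tfrac12Z_t|V_t|^2\,ds,\qquad d[Z_t,Z_u]=\rho_{tu}\,V_t\cdot V_u\,ds.
\end{equation}

\section{Main results}\label{s:main}

\subsection{Comparison and threshold}\label{s:general}

It is convenient to measure the size of a target on the scale of normal quantiles.

\begin{definition}
The \textit{universal threshold} $a_*(T)$ of a nonempty compact set $T\subseteq S^{n-1}$ is the supremum of all $a\in\R$ with the following property: for every $m$ and every Borel set $A\subseteq\R^m$ with $\gamma(A)\geq\Phi(-a)$, we have $\P(GT\cap A\neq\emptyset)\geq1/2$.
\end{definition}

By $(G1)$, the half-space $A=\{x_1\geq a\}$ satisfies
\begin{equation}\label{e:half}
\P(GT\cap A\neq\emptyset)\leq e^{-(a-w(T))^2/2},\qquad a\geq w(T).
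\end{equation}
In particular, $a_*(T)\leq w(T)+2$. Our first result bounds $a_*(T)$ from below for every $T$. Let $H$ be an $n\times n$ matrix with independent standard normal entries, and put
\[
w_2(T)=2^{-1/2}\,\E\sup_{t\in T}t\cdot Ht.
\]

\begin{theorem}\label{t:compare}
\begin{enumerate}
\item[$(i)$] Let $T\subseteq S^{n-1}$ be finite, and let $(\xi_t)_{t\in T}$ be a centered Gaussian vector with unit variances and covariances $r_{tu}\geq|\rho_{tu}|$. For any Borel sets $A_t\subseteq\R^m$ with $\gamma(A_t)=\Phi(-a_t)$, $a_t\in\R$,
\begin{equation}\label{e:compare}
\P(Gt\in A_t\text{ for some }t)\geq\P(\xi_t>a_t\text{ for some }t).
\end{equation}
\item[$(ii)$] Let $T\subseteq S^{n-1}$ be compact and let $a\leq w_2(T)$. Every Borel set $A\subseteq\R^m$ with $\gamma(A)\geq\Phi(-a)$ satisfies
\begin{equation}\label{e:w2}
\P(GT\cap A=\emptyset)\leq e^{-(w_2(T)-a)^2/2}.
\end{equation}
Moreover, there are absolute constants $c,C>0$ such that $c\,w(T)-C\leq a_*(T)\leq w(T)+2$.
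\end{enumerate}
\end{theorem}

\begin{remark}\label{r:negative}
When all $\rho_{tu}\geq0$, the choice $r=\rho$ in $(i)$ is the theorem of Neeman (2014). In general, \eqref{e:compare} fails for $r=\rho$. If $T=\{t,-t\}$, a symmetric target of measure $p<1/2$ is hit with probability $p$, while a half-space of that measure is hit with probability $2p$. For a general $T$, half-spaces can therefore be extremal only in an asymptotic sense.
\end{remark}

The next theorem establishes this asymptotic extremality.

\begin{theorem}\label{t:main}
For every $\eps\in(0,1)$ there are $c,C>0$, depending only on $\eps$, with the following property. Let $m,n\geq1$, let $T\subseteq S^{n-1}$ be compact with $w=w(T)>0$, and let $A\subseteq\R^m$ be a Borel set with
\begin{equation}\label{e:hyp}
\gamma(A)\geq\Phi\big(-(1-\eps)w\big).
\end{equation}
Then
\begin{equation}\label{e:main}
\P(GT\cap A=\emptyset)\leq C\log^3(2n)\,w^{-c}.
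\end{equation}
Consequently, if $T_n\subseteq S^{n-1}$ and $\log w(T_n)/\log\log n\to\infty$, then $a_*(T_n)/w(T_n)\to1$.
\end{theorem}

Because Theorem \ref{t:main} places no structural condition on $T$, it can be applied to random subsets of $T$. This turns it into a statement about the number of solutions.

\begin{corollary}\label{c:count}
Let $\eps\in(0,1)$, $a>0$ and $N\geq1$, and let $T\subseteq S^{n-1}$ be finite. Suppose that
\[
\P\big(\#\{t\in T:g\cdot t\geq(1+\eps)a\}\geq N\big)\geq1/2.
\]
Then every Borel set $A\subseteq\R^m$ with $\gamma(A)\geq\Phi(-a)$ satisfies
\[
\P\big(\#\{t\in T:Gt\in A\}\leq N/16\big)\leq C\log^3(2n)\,a^{-c},
\]
where $c,C>0$ depend only on $\eps$.
\end{corollary}

\subsection{The hypercube and the sphere}\label{s:cube}

\begin{corollary}\label{c:cube}
Fix $\eps\in(0,1/\pi)$. There is $c>0$ such that the following hold for all large $n$, uniformly over $m$ and over Borel sets $A\subseteq\R^m$.
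\begin{enumerate}
\item[$(i)$] If $\gamma(A)\geq e^{-(1/\pi-\eps)n}$, then $\P(GQ_n\cap A=\emptyset)\leq n^{-c}$.
\item[$(ii)$] If $\gamma(A)\geq e^{-(1/2-\eps)n}$, then $\P(GS^{n-1}\cap A=\emptyset)\leq e^{-cn}$.
\end{enumerate}
Both constants are optimal. Half-spaces of measure $e^{-(1/\pi+\eps)n}$ and $e^{-(1/2+\eps)n}$, respectively, are missed with probability tending to $1$.
\end{corollary}

\noindent\textbf{The first moment.} A union bound shows that $GQ_n$ typically misses any target of measure $e^{-(\log2+\eps)n}$. So, for any increasing family of targets, the transition to feasibility takes place in the range
\[
\frac1\pi-o(1)\leq\frac1n\log\frac1{\gamma(A)}\leq\log2+o(1).
\]
The worst possible ratio between the first moment exponent and the true one is exactly $\pi\log2\approx2.18$.

\medskip
\noindent\textbf{Perceptrons.} Take $A=U^m$ with $0<\gamma(U)<1$ and $m/n\to\alpha$. The binary perceptron has solutions with high probability when $\alpha\log(1/\gamma(U))<1/\pi$, and the spherical one when $\alpha\log(1/\gamma(U))<1/2$. These constants remain optimal within the class of product targets. Indeed, $[\kappa,\infty)^m$ is contained in a half-space at distance $\kappa\sqrt m$ from the origin. By \eqref{e:half}, it is missed when $\alpha\kappa^2>2/\pi$ or $\alpha\kappa^2>1$, respectively, and $\log(1/\Phi(-\kappa))\sim\kappa^2/2$ as $\kappa\to\infty$.

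\medskip
\noindent\textbf{Random subspaces.} Let $n\leq m$ and apply $(ii)$ to the cone over a Borel set $B\subseteq S^{m-1}$. If $B$ has normalized surface measure at least $e^{-(1/2-\eps)n}$, then a uniformly random $n$-dimensional subspace of $\R^m$ meets $B$ with probability at least $1-e^{-cn}$.

\subsection{Projection pursuit: which laws are attainable?}\label{s:pp}

View the rows $x_1,\ldots,x_m$ of $G$ as data points in $\R^n$, and let $m/n\to\alpha\in(0,\infty)$. Following Montanari and Zhou (2022), call a probability measure $P$ on $\R^k$ \textit{feasible} if there are orthonormal vectors $t_1,\ldots,t_k$, depending on the data, such that
\[
\frac1m\sum_{i=1}^m\delta_{(x_i\cdot t_1,\ldots,x_i\cdot t_k)}\longrightarrow P
\]
weakly, in probability. Write $\gamma_k=\mathcal N(0,I_k)$. For $k=1$, these authors proved that every feasible law satisfies the Wasserstein bound
\begin{equation}\label{e:MZ}
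W_2(P,\gamma_1)\leq\alpha^{-1/2}.
\end{equation}
Their explicit sufficient conditions require $P$ to be centered and to have finite $\chi^2$ divergence from $\gamma_k$. The smaller class of laws that Lipschitz algorithms can reach is studied by Huang et al.\ (2026). The following result needs neither centering nor a $\chi^2$ bound.

\begin{corollary}\label{c:pp}
For every $k\geq1$ and $\alpha>0$, each probability measure $P$ on $\R^k$ with
\[
\KL(P\,\|\,\gamma_k)\leq\frac1{2\alpha}
\]
is feasible. For no $k$ or $\alpha$ can $1/(2\alpha)$ be replaced by a larger number.
\end{corollary}

\section{Conclusion}\label{s:conclusion}

The measure of a target alone guarantees feasibility down to the level at which a half-space ceases to be hit. We proved this with the sharp constant for all configuration sets whose width exceeds every power of $\log n$, and up to an absolute constant in general. For the hypercube and the sphere, the critical measures are $e^{-(1/\pi+o(1))n}$ and $e^{-(1/2+o(1))n}$.

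Three questions are left open. We do not know whether the factor $\log^3(2n)$ in \eqref{e:main} can be removed, which would give $a_*(T)\sim w(T)$ whenever $w(T)\to\infty$. We do not know whether the failure probability in Corollary \ref{c:cube}$(i)$ is exponentially small. Finally, the optimal constant for the hypercube remains to be found when the target is required to be convex and symmetric.

\appendix

\section{Proofs and auxiliary results}

Fix a smooth nondecreasing function $\chi:\R\to[0,1]$ that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. We write $x_-=\max\{-x,0\}$ and use the notation of Section \ref{s:mart}.

\subsection{Comparison}

\begin{lemma}\label{l:drift}
Let $T$ be finite, and let $\xi$ be a centered Gaussian vector in $\R^T$, independent of $W$, with unit variances and covariances $r_{tu}$. Let $\Psi:\R^T\to[0,1]$ be of class $C^2$ with bounded first and second derivatives, and put $J(z)=\E\Psi(z+\xi)$. Then
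\[
J(Z(s))-\frac12\int_0^s\big(I_1(s')+I_2(s')\big)\,ds',\qquad0\leq s<1,
\]
is a martingale. Here, with $y=Z+\xi$,
\[
I_1=\sum_t|V_t|^2\,\E_\xi[y_t\,\partial_t\Psi(y)],\qquad
I_2=-\sum_{t\neq u}\Gamma_{tu}\,\E_\xi[\partial_t\partial_u\Psi(y)],
\]
and $\Gamma_{tu}=\frac12r_{tu}(|V_t|^2+|V_u|^2)-\rho_{tu}V_t\cdot V_u$. Moreover,
\begin{equation}\label{e:Gamma}
|\Gamma_{tu}(s)|\leq\frac2{1-s},\qquad\text{and}\qquad\Gamma_{tu}\geq0\ \text{ if }r_{tu}\geq|\rho_{tu}|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:sde}, twice the drift of $J(Z)$ is
\[
\sum_t|V_t|^2\big(Z_t\partial_tJ+\partial_t^2J\big)+\sum_{t\neq u}\rho_{tu}\,(V_t\cdot V_u)\,\partial_t\partial_uJ.
\]
Gaussian integration by parts gives $\E_\xi[\xi_t\partial_t\Psi(y)]=\partial_t^2J+\sum_{u\neq t}r_{tu}\partial_t\partial_uJ$. Therefore
\[
Z_t\partial_tJ+\partial_t^2J=\E_\xi[y_t\partial_t\Psi(y)]-\sum_{u\neq t}r_{tu}\partial_t\partial_uJ.
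\]
Substituting this and symmetrizing in $t,u$ yields $I_1+I_2$. By \eqref{e:V}, the stochastic integral in $J(Z)$ has a bounded integrand on compact subintervals of $[0,1)$, so it is a martingale. Finally, \eqref{e:Gamma} follows from \eqref{e:V} and $2|V_t\cdot V_u|\leq|V_t|^2+|V_u|^2$.
\end{proof}

\noindent{\sc Proof of Theorem \ref{t:compare}}: For $(i)$, let $\eta>0$ and apply Lemma \ref{l:drift} to
\[
\Psi(y)=1-\prod_{t\in T}\big(1-\chi(y_t/\eta)\big).
\]
The derivative $\partial_t\Psi$ is nonnegative and vanishes when $y_t\leq0$, so $I_1\geq0$. For $t\neq u$ we have $\partial_t\partial_u\Psi\leq0$, so $I_2\geq0$ by \eqref{e:Gamma}. Hence $\E J(Z(s))\geq J(Z(0))$.

As $s\to1$, martingale convergence shows that, almost surely, $Z_t(s)\to+\infty$ if $Gt\in A_t$ and $Z_t(s)\to-\infty$ otherwise. By bounded convergence, $\E J(Z(s))$ tends to the left side of \eqref{e:compare}. Since $Z_t(0)=-a_t$, the quantity $J(Z(0))$ tends to the right side as $\eta\to0$.

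For $(ii)$, let $g_0$ be a standard normal variable independent of $H$, and set $\xi_t=(g_0+t\cdot Ht)/\sqrt2$. Then
\[
r_{tu}=\tfrac12(1+\rho_{tu}^2)\geq|\rho_{tu}|,\qquad\E\sup_T\xi=w_2(T).
\]
We may assume that $\gamma(A)<1$. For finite $T$, \eqref{e:w2} follows from $(i)$ and $(G1)$. The general case follows by taking increasing finite subsets with dense union. In particular, $a_*(T)\geq w_2(T)-2$.

Now let $Y_t=|g\cdot t|/\sqrt2$. For either sign, $|Y_t-Y_u|\leq|g\cdot(t\pm u)|/\sqrt2$. For one of the signs, $g\cdot(t\pm u)/\sqrt2$ has variance
\[
1-|\rho_{tu}|\leq1-\rho_{tu}^2=\E(\xi_t-\xi_u)^2.
\]
So $(G3)$ gives $w(T)\leq1+Cw_2(T)$. Together with \eqref{e:half}, this proves the bounds on $a_*(T)$. \hfill$\Box$

\subsection{The sharp threshold}

The first lemma says that, after a small random perturbation, two samples from any Gibbs measure on the sphere rarely have a negative inner product. The qualitative statement is Talagrand's positivity principle (Talagrand (2003), Panchenko (2007)). We follow its standard proof through the identities of Ghirlanda and Guerra (1998), as presented in Panchenko (2013), Chapter 3, with test functions chosen to give a polynomial rate.

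\begin{lemma}\label{l:pos}
For each $\kappa\in(0,1)$ there are $c,C>0$ with the following property. Let $v\geq16$ and let $\tau_1,\ldots,\tau_N$ be unit vectors. There is a random vector $h\in\R^N$, whose law is a mixture of centered Gaussian laws with coordinate variances at most $v^3$, such that for every $\ell\in\R^N$,
\begin{equation}\label{e:pos}
\E\sum_{i,j}P_iP_j\one_{\{\tau_i\cdot\tau_j\leq-\kappa\}}\leq Cv^{-c},\qquad P_i=\frac{e^{\ell_i+h_i}}{\sum_je^{\ell_j+h_j}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d=\lfloor\frac14\log_2v\rfloor\geq1$. Let $g_1,\ldots,g_d$ be independent centered Gaussian vectors in $\R^N$ with $\E g_p(i)g_p(j)=(\tau_i\cdot\tau_j)^p$. Let $x_1,\ldots,x_d$ be independent and uniform on $[1,2]$, and set
\[
h_i=v\sum_{p=1}^dx_pg_p(i).
\]
Given $x$, the variance of $h_i$ is at most $4dv^2\leq v^3$. We write $\langle\cdot\rangle$ for the average over independent samples $i_1,i_2,\ldots$ from $(P_i)$, and $R_{l,l'}=\tau_{i_l}\cdot\tau_{i_{l'}}$. The symbols $\E_g$ and $\E_x$ denote partial expectations.

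\medskip
\noindent\textit{Step 1: self-averaging.} Let $\Delta_p=\E_g\langle|g_p(i_1)-\E_g\langle g_p\rangle|\rangle$. We claim that
\begin{equation}\label{e:self}
\E_x\Delta_p\leq24\sqrt{vd}.
\end{equation}
Fix the $x_q$ with $q\neq p$. Regard $\Theta=\log\sum_ie^{\ell_i+h_i}$ and $\bar\Theta=\E_g\Theta$ as convex functions of $x_p\in[0,3]$. We have
\[
\Theta'=v\langle g_p\rangle,\qquad\Theta''=v^2\langle(g_p-\langle g_p\rangle)^2\rangle,\qquad
\bar\Theta'=v^2x_p\E_g\langle1-R_{1,2}^p\rangle\in[0,6v^2],
\]
the last identity by Gaussian integration by parts. It follows that
\begin{equation}\label{e:thermal}
\int_1^2\E_g\langle(g_p-\langle g_p\rangle)^2\rangle\,dx_p\leq6.
\end{equation}
The Gaussian Poincar\'e inequality gives $\E_g|\Theta-\bar\Theta|\leq3v\sqrt d$ on $[0,3]$. For $0<y\leq1$ and $x_p\in[1,2]$, convexity gives
\[
|\Theta'(x_p)-\bar\Theta'(x_p)|\leq\bar\Theta'(x_p+y)-\bar\Theta'(x_p-y)+\frac1y\sum_{j=-1}^1|(\Theta-\bar\Theta)(x_p+jy)|.
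\]
Take expectations, integrate over $[1,2]$ and divide by $v$. The result is
\[
\int_1^2\E_g|\langle g_p\rangle-\E_g\langle g_p\rangle|\,dx_p\leq12vy+\frac{9\sqrt d}y.
\]
With $y=v^{-1/2}$, this and \eqref{e:thermal} prove \eqref{e:self}.

\medskip
\noindent\textit{Step 2: approximate identities.} Let $f=f(i_1,\ldots,i_k)$ satisfy $|f|\leq1$, and let $l\leq k$. Integration by parts gives
\[
\E_g\langle fg_p(i_l)\rangle=vx_p\,\E_g\Big\langle f\Big(\sum_{l'\leq k}R_{l,l'}^p-kR_{l,k+1}^p\Big)\Big\rangle.
\]
The left side is within $\Delta_p$ of $\E_g\langle f\rangle\E_g\langle g_p\rangle=vx_p\E_g\langle f\rangle\E_g\langle1-R_{1,2}^p\rangle$. Let $Q$ be a polynomial of degree at most $d$ whose coefficients are at most $2^d$ in absolute value. By linearity,
\begin{equation}\label{e:GG}
\Big|k\E_g\langle fQ(R_{l,k+1})\rangle-\E_g\langle f\rangle\E_g\langle Q(R_{1,2})\rangle-\sum_{l'\leq k,\ l'\neq l}\E_g\langle fQ(R_{l,l'})\rangle\Big|\leq\Delta,
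\end{equation}
where $\Delta=2^dv^{-1}\sum_p\Delta_p$. The constant term of $Q$ contributes zero to the left side. By \eqref{e:self}, $\E_x\Delta\leq24d^{3/2}v^{-1/4}\leq Cv^{-1/5}$.

\medskip
\noindent\textit{Step 3: pairwise obtuse samples.} Let $k_0=\lceil2/\kappa\rceil+2$ and $\kappa_k=\kappa(1-k/(2k_0))$ for $1\leq k\leq k_0$. Let $f_k$ be the indicator that $R_{l,l'}\leq-\kappa_k$ for all $l<l'\leq k$. Then $f_1=1$. Also $f_{k_0}=0$, since otherwise the sum of the $k_0$ sampled vectors would have squared norm at most $k_0-k_0(k_0-1)\kappa/2<0$.

For $k<k_0$ and $\rho\in[-1,1]$, let $Q_k(\rho)$ be the probability that the average of $d$ independent signs, each with mean $\rho$, exceeds $-(\kappa_k+\kappa_{k+1})/2$. This is a sum of at most $2^d$ products of $d$ factors $(1\pm\rho)/2$, so \eqref{e:GG} applies to it. By Hoeffding's inequality,
\[
Q_k\leq\eta\ \text{ on }[-1,-\kappa_k],\qquad Q_k\geq1-\eta\ \text{ on }[-\kappa_{k+1},1],
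\]
where $\eta=\exp\{-d\kappa^2/(32k_0^2)\}\leq Cv^{-c}$. In particular,
\[
f_{k+1}\geq f_k\Big(1-\sum_{l\leq k}Q_k(R_{l,k+1})\Big)-k\eta.
\]
Put $\mu=\E_g\langle\one_{\{R_{1,2}\leq-\kappa\}}\rangle$. Then $\E_g\langle Q_k(R_{1,2})\rangle\leq1-\mu+\eta$, and $f_kQ_k(R_{l,l'})\leq\eta$ for distinct $l,l'\leq k$. Averaging \eqref{e:GG} over $l$ therefore gives
\[
\sum_{l\leq k}\E_g\langle f_kQ_k(R_{l,k+1})\rangle\leq(1-\mu)\E_g\langle f_k\rangle+k\eta+\Delta.
\]
Hence $\E_g\langle f_{k+1}\rangle\geq\mu\,\E_g\langle f_k\rangle-2k_0\eta-\Delta$. Iterating from $f_1=1$ to $f_{k_0}=0$ yields
\[
\mu^{k_0-1}\leq k_0(2k_0\eta+\Delta).
\]
Taking $\E_x$ and applying Jensen's inequality proves \eqref{e:pos}.
\end{proof}

We now show that, until very shortly before time $1$, either many solutions are expected or one configuration is already almost certain to be a solution.

\begin{proposition}\label{p:many}
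For each $\eps\in(0,1)$ there are $c,C,w_0>0$ with the following property. Let $T$ be finite with $w=w(T)\geq w_0$, and suppose that $\Phi(-(1-\eps)w)\leq\gamma(A_t)<1$ for all $t$. Put $\lambda=\eps w/10$. Then, for $0\leq s<1$,
\begin{equation}\label{e:many}
\P\Big(S(s)<w\ \text{ and }\ \max_tZ_t(s)<\frac\lambda2\Big)\leq Cw^{-c}\Big(1+\log\frac1{1-s}\Big).
\end{equation}
\end{proposition}

\begin{proof}
All constants depend only on $\eps$, and $w$ is assumed large.

\medskip
\noindent\textit{Step 1: the reference process.} With $g_0$ a standard normal variable independent of $g$, let
\[
\xi_t=\sqrt{\eps/2}\,g_0+\sqrt{1-\eps/2}\;g\cdot t,\qquad r_{tu}=\frac\eps2+\Big(1-\frac\eps2\Big)\rho_{tu}.
\]
Then $r_{tu}\geq|\rho_{tu}|$ whenever $\rho_{tu}\geq-\eps/4$. Call the other pairs $(t,u)$ \textit{obtuse}. Since $Z_t(0)\geq-(1-\eps)w$,
\begin{equation}\label{e:start}
\E\max_t(Z_t(0)+\xi_t)\geq(1-\eps/2)w-(1-\eps)w=5\lambda.
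\end{equation}

Choose a maximal $(\eps/16)$-separated subset $\tau_1,\ldots,\tau_N$ of $T$. Partition $T$ into cells $T_i\ni\tau_i$ whose points are within $\eps/16$ of $\tau_i$. If $t\in T_i$ and $u\in T_j$ form an obtuse pair, then
\begin{equation}\label{e:obtuse}
\tau_i\cdot\tau_j\leq-\eps/8,\quad\text{and in particular }i\neq j.
\end{equation}
By $(G2)$, $\log N\leq Cw^2$. So we can fix $K=K(\eps)\geq1$ such that $\beta=Kw$ satisfies $\log N\leq\beta\lambda/4$. Let $h$ be given by Lemma \ref{l:pos} with $\kappa=\eps/8$ and $v=\sqrt w$. The event $\mathcal E=\{\max_i|h_i|\leq\beta\lambda/4\}$ satisfies
\begin{equation}\label{e:E}
\P(\mathcal E^c)\leq2N\exp\Big\{-\frac{(\beta\lambda/4)^2}{2w^{3/2}}\Big\}\leq2\exp\{Cw^2-cw^{5/2}\}\leq e^{-w}.
\end{equation}

\medskip
\noindent\textit{Step 2: the test function.} We smooth the maximum at two temperatures, one inside the cells and one across them. Let $b=\max\{\beta,\log\#T\}$. For $y\in\R^T$, define
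\[
L_i(y)=\frac1b\log\sum_{t\in T_i}e^{by_t},\qquad
F(y)=\frac1\beta\log\sum_{i=1}^Ne^{\beta L_i(y)+h_i},\qquad
\Psi(y)=\E_h\Big[\one_{\mathcal E}\,\chi\Big(\frac{F(y)}\lambda-2\Big)\Big].
\]
On $\mathcal E$ we have $|F(y)-\max_ty_t|\leq1+\lambda/2\leq\lambda$. Hence
\begin{equation}\label{e:sandwich}
\P(\mathcal E)\,\one_{\{\max y\geq4\lambda\}}\leq\Psi(y)\leq\one_{\{\max y\geq\lambda\}}.
\end{equation}
For $t\in T_i$, put
\[
P_i=e^{\beta L_i+h_i-\beta F},\qquad q_t=e^{b(y_t-L_i)},\qquad p_t=P_iq_t.
\]
These are probability vectors on the set of cells, on $T_i$ and on $T$, respectively. Direct differentiation gives, for $t\in T_i$ and $u\neq t$,
\begin{equation}\label{e:deriv}
\partial_tF=p_t,\qquad-\partial_t\partial_uF=\beta p_tp_u+\one_{\{u\in T_i\}}(b-\beta)P_iq_tq_u\geq0.
\end{equation}
The first and second derivatives of $F$ are bounded uniformly in $y$ and $h$, so Lemma \ref{l:drift} applies to $\Psi$.

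\medskip
\noindent\textit{Step 3: the term $I_1$.} Suppose that $\mathcal E$ holds and $\chi'(F/\lambda-2)\neq0$, so that $F\geq2\lambda$. Since $y_t\leq L_i$ on $T_i$,
\[
\sum_{t\in T_i}q_t(y_t)_-\leq(L_i)_-+\sum_{t\in T_i}q_t(L_i-y_t)=(L_i)_-+\frac1b\sum_{t\in T_i}q_t\log\frac1{q_t}\leq(L_i)_-+1.
\]
Furthermore,
\[
P_i(L_i)_-\leq e^{\beta\lambda/4-2\beta\lambda}\,(L_i)_-e^{\beta L_i}\leq e^{-\beta\lambda}/\beta\leq1/N.
\]
Thus $\sum_tp_t(y_t)_-\leq2$. Since $\partial_t\Psi=\lambda^{-1}\E_h[\one_{\mathcal E}\chi'p_t]\geq0$, the bound \eqref{e:V} gives
\begin{equation}\label{e:I1}
I_1(s)\geq-\frac{2\|\chi'\|_\infty}{\lambda(1-s)}.
\end{equation}

\medskip
\noindent\textit{Step 4: the term $I_2$.} For $t\neq u$,
\[
-\partial_t\partial_u\Psi=\E_h\Big[\one_{\mathcal E}\Big(\frac{\chi'}\lambda(-\partial_t\partial_uF)-\frac{\chi''}{\lambda^2}p_tp_u\Big)\Big].
\]
The term containing $\chi'$ is nonnegative by \eqref{e:deriv}. By \eqref{e:Gamma}, it can contribute negatively to $I_2$ only for obtuse pairs. By \eqref{e:obtuse}, \eqref{e:deriv} and Lemma \ref{l:pos} with $\ell_i=\beta L_i(y)$, we have, for every $y$,
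\[
\E_h\sum_{(t,u)\text{ obtuse}}(-\partial_t\partial_uF)\leq\beta\,\E_h\sum_{i,j}P_iP_j\one_{\{\tau_i\cdot\tau_j\leq-\eps/8\}}\leq C\beta w^{-c}.
\]
As $\beta/\lambda=10K/\eps$ and $\sum_{t,u}p_tp_u=1$, it follows that
\begin{equation}\label{e:I2}
I_2(s)\geq-\frac2{1-s}\Big(Cw^{-c}+\frac{\|\chi''\|_\infty}{\lambda^2}\Big).
\end{equation}

\medskip
\noindent\textit{Step 5: conclusion.} By \eqref{e:start}, \eqref{e:E}, \eqref{e:sandwich} and $(G1)$, we have $J(Z(0))\geq1-e^{-w}-e^{-\lambda^2/2}$. Lemma \ref{l:drift}, \eqref{e:I1} and \eqref{e:I2} now give
\begin{equation}\label{e:EJ}
\E[1-J(Z(s))]\leq Cw^{-c}\Big(1+\log\frac1{1-s}\Big).
\end{equation}
Since $\Phi$ is log-concave, the ratio $\Phi(z-\lambda)/\Phi(z)$ increases in $z$. It is therefore at most $2\Phi(-\lambda/2)$ for $z\leq\lambda/2$. On the event in \eqref{e:many}, the upper bound in \eqref{e:sandwich} yields
\[
J(Z(s))\leq\sum_t\Phi(Z_t(s)-\lambda)\leq2\Phi(-\lambda/2)\,S(s)\leq2w\,\Phi(-\lambda/2)\leq\tfrac12.
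\]
Markov's inequality and \eqref{e:EJ} prove \eqref{e:many}.
\end{proof}

The bound \eqref{e:many} degenerates as $s\to1$, so the last instants need a different argument. It rests on the fact that a polynomial changes little, in relative terms, under a small Gaussian noise. The next lemma and its proof follow Kane (2014) and Kelley and Meka (2022). We include the details because a crude dependence on the degree is enough here.

\begin{lemma}\label{l:poly}
Let $X,Y$ be independent standard Gaussian vectors of the same dimension, let $p$ be a real polynomial of degree at most $D\geq1$, and let $0<\theta\leq1/2$. Put $\widetilde X=\sqrt{1-\theta}X+\sqrt\theta Y$ and $q(X)=\E[p(\widetilde X)\,|\,X]$. Then, with $C$ absolute,
\[
\P\big(|p(\widetilde X)-q(X)|>\tfrac12|q(X)|\big)\leq CD^3\theta^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $u$ be a nonzero real polynomial of degree at most $D$. Almost surely,
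\[
u(X\cos\omega+Y\sin\omega)=e^{-iD\omega}R(e^{i\omega})
\]
for a nonzero complex polynomial $R$ with at most $2D$ roots $z_j$. The logarithmic derivative in $\omega$ has modulus at most $D+\sum_j|e^{i\omega}-z_j|^{-1}$. For uniform $\omega$ and $0<\eta\leq1$, each event $\{|e^{i\omega}-z_j|\leq\eta\}$ has probability at most $\eta$. For each $\omega$, the vector $X\cos\omega+Y\sin\omega$ and its derivative have the joint law of $(X,Y)$. Hence
\[
\P\big(|Y\cdot\nabla u(X)|>3D\eta^{-1}|u(X)|\big)\leq2D\eta.
\]
This bound is trivial for $\eta>1$. Given $X$, we have $|Y\cdot\nabla u(X)|\geq\frac12|\nabla u(X)|$ with probability at least $1/2$. So, for all $\Lambda>0$,
\begin{equation}\label{e:scalar}
\P\big(|\nabla u(X)|>\Lambda|u(X)|\big)\leq24D^2/\Lambda.
\end{equation}
This also holds for $u=0$.

Next let $U$ be a vector-valued polynomial of degree at most $D$. Put $u=\zeta\cdot U$, where $\zeta$ is an independent standard Gaussian vector. Given $X$, the variable $|\nabla u(X)|^2$ has mean $|\nabla U(X)|^2$ and second moment at most $3|\nabla U(X)|^4$. By the Paley--Zygmund inequality, it is at least half of its mean with probability at least $1/12$. By Chebyshev's inequality, $|u(X)|\leq5|U(X)|$ with probability at least $24/25$. Both events hold with conditional probability greater than $1/24$. Applying \eqref{e:scalar} conditionally on $\zeta$, we obtain
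\[
\P\big(|\nabla U(X)|>\Lambda|U(X)|\big)\leq CD^2/\Lambda.
\]

Use this for $U=\nabla^kq$, $0\leq k<D$, with $\Lambda=\theta^{-1/3}$. Outside an event of probability $CD^3\theta^{1/3}$, we have $|\nabla^kq(X)|\leq\Lambda^k|q(X)|$ for all $k$. For such $X$, $(G4)$ gives
\[
\Var\big(p(\widetilde X)\,|\,X\big)=\sum_{k\geq1}\Big(\frac\theta{1-\theta}\Big)^k\frac{|\nabla^kq(X)|^2}{k!}\leq\big(e^{2\theta^{1/3}}-1\big)q(X)^2\leq C\theta^{1/3}q(X)^2.
\]
Chebyshev's inequality completes the proof.
\end{proof}

The number of solutions is a polynomial of controlled degree, up to an error of the order of the square root of its mean. Combined with Lemma \ref{l:poly}, this gives the following criterion.

\begin{proposition}\label{p:two}
Let $T\subseteq S^{n-1}$ be finite and $\delta$-separated, and let $D\geq\max\{1,8\delta^{-2}\log\#T\}$ be an integer. Let $0\leq s<s'<1$ satisfy $1-s'=\theta(1-s)$ with $\theta\leq1/2$. Then, for every $K>0$ and with $C$ absolute,
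\[
\P\big(S(1)=0\ \text{ and }\ S(s')\geq K\sqrt{S(s)}\big)\leq C\big(K^{-2}+D^3\theta^{1/3}\big).
\]
\end{proposition}

\begin{proof}
We argue conditionally on $\F_s$. The matrix $\widetilde G=(W(1)-W(s))/\sqrt{1-s}$ is standard Gaussian, and
\[
S(1)=\sum_t\one_{B_t}(\widetilde Gt),\qquad B_t=\frac{A_t-W(s)t}{\sqrt{1-s}},\qquad\gamma(B_t)=M_t(s).
\]
Expand each $\one_{B_t}$ in Hermite polynomials. Write $S(1)=p(\widetilde G)+e$, where $p$ collects the terms of degree at most $D$. By $(G4)$ and the Cauchy--Schwarz inequality,
\[
\E[e^2\,|\,\F_s]\leq\sum_{t,u}|\rho_{tu}|^D\sqrt{M_t(s)M_u(s)}\leq S(s)\max_t\sum_u|\rho_{tu}|^D.
\]
Fix $t$. By separation, at most one $u\in T$ satisfies $|t+u|<\delta/2$. Apart from this point and $t$ itself, every $u$ has $|\rho_{tu}|\leq1-\delta^2/8$. Therefore
\[
\E[e^2\,|\,\F_s]\leq\big(2+\#T\,e^{-D\delta^2/8}\big)S(s)\leq3S(s).
\]

Now write $\widetilde G=\sqrt{1-\theta}X+\sqrt\theta Y$, where $X$ and $Y$ are the normalized increments of $W$ over $[s,s']$ and $[s',1]$. Then $S(s')=q(X)+e'$, with $q$ as in Lemma \ref{l:poly} and $e'=\E[e\,|\,\F_{s'}]$. By the inequalities of Jensen and Chebyshev, both $|e|$ and $|e'|$ are at most $\frac15K\sqrt{S(s)}$, outside an event of probability $150K^{-2}$. If in addition $S(1)=0$ and $S(s')\geq K\sqrt{S(s)}$, then
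\[
|p(\widetilde G)|\leq\tfrac15K\sqrt{S(s)},\qquad q(X)\geq\tfrac45K\sqrt{S(s)}>0.
\]
This forces $|p(\widetilde G)-q(X)|>\frac12|q(X)|$, and Lemma \ref{l:poly} applies.
\end{proof}

\noindent{\sc Proof of Theorem \ref{t:main}}: By enlarging $C$, we may assume that $w$ is larger than any given constant depending on $\eps$. We may also assume that $\gamma(A)<1$.

Let $T'$ be a maximal $n^{-1/2}$-separated subset of $T$. Then $w(T')\geq w-n^{-1/2}\E|g|\geq w-1$, so \eqref{e:hyp} holds for $T'$ with $\eps/2$ in place of $\eps$. A volume comparison gives $\log\#T'\leq n\log(3\sqrt n)\leq2n^2$. After renaming, we may thus assume that $T$ is $n^{-1/2}$-separated and that $\log\#T\leq2n^2$.

Take $A_t=A$ for all $t$, and set
\[
D=16n^3,\qquad\theta=(2n)^{-39},\qquad k_1=\lceil4\log(2n^2)\rceil,\qquad s_k=1-\theta^k\quad(0\leq k\leq k_1).
\]
These values of $D$ and $\theta$ are admissible in Proposition \ref{p:two}. Since $w\leq\sqrt n$, we have $D^3\theta^{1/3}\leq1/n\leq w^{-2}$. Let $\lambda=\eps w/10$. We cover the event $\{S(1)=0\}$ by three cases.

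\medskip
\noindent\textit{Case 1: $\max_tZ_t(s_k)\geq\lambda/2$ for some $k$.} For a given $k$, on this event the conditional probability of $\{S(1)=0\}$ given $\F_{s_k}$ is at most $1-\max_tM_t(s_k)\leq\Phi(-\lambda/2)$. The total contribution is at most $(k_1+1)\Phi(-\lambda/2)$.

\medskip
\noindent\textit{Case 2: Case 1 fails and $S(s_k)<w$ for some $k$.} By Proposition \ref{p:many}, this has probability at most
\[
\sum_{k=0}^{k_1}Cw^{-c}\big(1+39k\log(2n)\big)\leq Cw^{-c}\log^3(2n).
\]

\noindent\textit{Case 3: $S(s_k)\geq w$ for all $k\leq k_1$.} Suppose that $S(s_{k+1})<S(s_k)^{3/4}$ for every $k<k_1$. Since $\log(4/3)>1/4$, we would have
\[
\log w\leq\log S(s_{k_1})\leq(3/4)^{k_1}\log\#T\leq1,
\]
which is false for large $w$. So some $k<k_1$ satisfies
\[
S(s_{k+1})\geq S(s_k)^{3/4}\geq w^{1/4}\sqrt{S(s_k)}.
\]
By Proposition \ref{p:two} with $K=w^{1/4}$ and a union bound over $k$, this case contributes at most $Ck_1(w^{-1/2}+w^{-2})$.

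\medskip
Adding the three bounds proves \eqref{e:main}. If $\log w(T_n)/\log\log n\to\infty$, its right side tends to $0$ for every fixed $\eps$. Together with \eqref{e:half}, this gives $a_*(T_n)/w(T_n)\to1$. \hfill$\Box$

\subsection{Counting and applications}

\noindent{\sc Proof of Corollary \ref{c:count}}: We may assume that $a$ is large in terms of $\eps$. Form $T'$ by keeping each point of $T$ with probability $\min\{1,2/N\}$, independently of everything else. A fixed set of at least $N$ points meets $T'$ with probability at least $1-e^{-2}$. Hence the event
\[
\mathcal A=\{g\cdot t\geq(1+\eps)a\text{ for some }t\in T'\}
\]
has probability at least $(1-e^{-2})/2>2/5$. Call $T'$ \textit{good} if $\P(\mathcal A\,|\,T')\geq1/5$. Since $\frac14+\frac34\cdot\frac15=\frac25$, the set $T'$ is good with probability at least $1/4$.

By $(G1)$, a good set has $w(T')\geq(1+\eps)a-2$, and so $a\leq(1-\eps/3)w(T')$. Theorem \ref{t:main}, applied conditionally on $T'$, gives
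\[
\P(T'\text{ is good and contains no solution})\leq C\log^3(2n)\,a^{-c}.
\]
On the other hand, fix $G$ for which $T$ contains at most $N/16$ solutions. Then $T'$ contains one of them with probability at most $1/8$. So $T'$ is good and contains no solution with probability at least $1/8$. Comparing the two bounds proves the claim. \hfill$\Box$

\bigskip
\noindent{\sc Proof of Corollary \ref{c:cube}}: We have $w(Q_n)=\sqrt{2n/\pi}$, and $\Phi(-a)\leq e^{-a^2/2}$ for $a\geq0$. So $(i)$ follows from Theorem \ref{t:main}.

The supremum of $t\cdot Ht$ over the sphere is the largest eigenvalue of $(H+H^\top)/2$, whose off-diagonal entries have variance $1/2$. By Wigner's semicircle law, its mean is at least $(1-o(1))\sqrt{2n}$. Thus $w_2(S^{n-1})\geq(1-o(1))\sqrt n$, and $(ii)$ follows from \eqref{e:w2} with $a=\sqrt{(1-2\eps)n}$. The same argument works for a finite subset of the sphere on which $w_2$ is within $1$ of $w_2(S^{n-1})$, so a solution can be chosen measurably.

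Optimality follows from \eqref{e:half}, the bound $w(S^{n-1})\leq\sqrt n$, and $-\log\Phi(-a)\sim a^2/2$. \hfill$\Box$

\bigskip
\noindent{\sc Proof of Corollary \ref{c:pp}}: Suppose first that $\KL(P\|\gamma_k)<1/(2\alpha)$. Fix a finite partition $\mathcal I$ of $\R$ into intervals of positive length. The \textit{label} of a real number is the interval that contains it. Let $\nu$ be the law of the label under $\gamma_1$, and let $\pi_j$ be the joint law of the labels of the first $j$ coordinates under $P$. Put
\[
H_j=\KL(\pi_j\|\nu^{\otimes j})-\KL(\pi_{j-1}\|\nu^{\otimes(j-1)}),\qquad1\leq j\leq k,
\]
where the second term is $0$ for $j=1$. By the data processing inequality, $H_j\geq0$ and $\sum_jH_j<1/(2\alpha)$. We can therefore split the $n$ columns of $G$ into $k$ blocks whose sizes $n_j$ satisfy $\lim n_j/(2m)>H_j$.

Choose laws $\pi^{(m)}\to\pi_k$ on $\mathcal I^k$ whose masses are multiples of $1/m$, and let $\pi_j^{(m)}$ be the marginal of the first $j$ coordinates. We construct unit vectors $t_j$, with $t_j$ supported on block $j$ and depending only on the first $j$ blocks, such that the labels of $(x_i\cdot t_1,\ldots,x_i\cdot t_j)$, $i\leq m$, have empirical law $\pi_j^{(m)}$.

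Suppose that $t_1,\ldots,t_{j-1}$ have been found. Let $A_j$ be the set of $z\in\R^m$ for which the labels of $(x_i\cdot t_1,\ldots,x_i\cdot t_{j-1},z_i)$ have empirical law $\pi_j^{(m)}$. Its Gaussian measure is a product of multinomial probabilities, one for each element of $\mathcal I^{j-1}$. Stirling's formula gives
\[
\gamma(A_j)=\exp\{-m(H_j+o(1))\}.
\]
The set $A_j$ is independent of block $j$. By Corollary \ref{c:cube}$(ii)$ applied to that block, a suitable $t_j$ exists with probability tending to $1$. The vectors $t_1,\ldots,t_k$ have disjoint supports, so they are orthonormal.

Now take a sequence of partitions whose bounded intervals shrink in length and exhaust $\R$. Letting the partition change slowly enough with $m$, we find that $P$ is feasible. If $\KL(P\|\gamma_k)=1/(2\alpha)$, convexity of the divergence shows that the previous case applies to $(1-\eta)P+\eta\gamma_k$ for every $\eta\in(0,1)$. Letting $\eta\to0$ slowly shows again that $P$ is feasible.

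Finally, $P=\mathcal N(\mu e_1,I_k)$ has divergence $\mu^2/2$ from $\gamma_k$. If it is feasible, so is its first marginal, and \eqref{e:MZ} gives $\mu^2\leq1/\alpha$. So the radius $1/(2\alpha)$ cannot be increased. \hfill$\Box$

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Abbe, E., Li, S. and Sly, A. (2021), Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron, \textit{FOCS 2021}.
\item Altschuler, D. J. (2023), Zero-one laws for random feasibility problems, arXiv:2309.13133.
\item Aubin, B., Perkins, W. and Zdeborov\'a, L. (2019), Storage capacity in symmetric binary perceptrons, \textit{J. Phys. A} \textbf{52}.
\item Bakry, D. and Ledoux, M. (1996), L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, \textit{Invent. Math.} \textbf{123}.
\item Bickel, P. J., Kur, G. and Nadler, B. (2018), Projection pursuit in high dimensions, \textit{Proc. Natl. Acad. Sci. USA} \textbf{115}.
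\item Bolthausen, E., Nakajima, S., Sun, N. and Xu, C. (2022), Gardner formula for Ising perceptron models at small densities, \textit{COLT 2022}, arXiv:2111.02855.
\item Borell, C. (1985), Geometric bounds on the Ornstein--Uhlenbeck velocity process, \textit{Z. Wahrsch. Verw. Gebiete} \textbf{70}.
\item Chen, H.-B. and Mourrat, J.-C. (2026), On Hamilton--Jacobi equations and perceptron models, arXiv:2611.20870.
\item Diaconis, P. and Freedman, D. (1984), Asymptotics of graphical projection pursuit, \textit{Ann. Statist.} \textbf{12}.
\item Ding, J. and Sun, N. (2019), Capacity lower bound for the Ising perceptron, \textit{STOC 2019}.
\item Eldan, R. (2015), A two-sided estimate for the Gaussian noise stability deficit, \textit{Invent. Math.} \textbf{201}.
\item Ghirlanda, S. and Guerra, F. (1998), General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity, \textit{J. Phys. A} \textbf{31}.
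\item Gordon, Y. (1988), On Milman's inequality and random subspaces which escape through a mesh in $\R^n$, \textit{Lecture Notes in Math.} \textbf{1317}.
\item Huang, B. (2024), Capacity threshold for the Ising perceptron, \textit{FOCS 2024}, arXiv:2404.18902.
\item Huang, B., Sellke, M. and Sun, N. (2026), Algorithmic threshold for high-dimensional projection pursuit I: general theory, arXiv:2608.29416.
\item Isaksson, M. and Mossel, E. (2012), Maximally stable Gaussian partitions with discrete applications, \textit{Israel J. Math.} \textbf{189}.
\item Kahn, J. and Kalai, G. (2007), Thresholds and expectation thresholds, \textit{Combin. Probab. Comput.} \textbf{16}.
\item Kane, D. M. (2014), The correct exponent for the Gotsman--Linial conjecture, \textit{Comput. Complexity} \textbf{23}.
\item Karmarkar, N., Karp, R. M., Lueker, G. S. and Odlyzko, A. M. (1986), Probabilistic analysis of optimum partitioning, \textit{J. Appl. Probab.} \textbf{23}.
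\item Kelley, Z. and Meka, R. (2022), Random restrictions and PRGs for PTFs in Gaussian space, \textit{CCC 2022}.
\item Maillard, A. (2025), Average-case matrix discrepancy: satisfiability bounds, \textit{Random Structures Algorithms}.
\item Montanari, A. and Zhou, K. (2022), Overparametrized linear dimensionality reductions: from projection pursuit to two-layer neural networks, arXiv:2206.06526.
\item Mossel, E. and Neeman, J. (2015), Robust optimality of Gaussian noise stability, \textit{J. Eur. Math. Soc.} \textbf{17}.
\item Neeman, J. (2014), A multidimensional version of noise stability, \textit{Electron. Commun. Probab.} \textbf{19}, arXiv:1307.8082.
\item OpenAI (2026a), The free energy of the Ising random perceptron, preprint, github.com/openai/math.
\item OpenAI (2026b), The free energy of the spherical random perceptron, preprint, github.com/openai/math.
\item Panchenko, D. (2007), A note on Talagrand's positivity principle, \textit{Electron. Commun. Probab.} \textbf{12}.
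\item Panchenko, D. (2013), \textit{The Sherrington--Kirkpatrick Model}, Springer.
\item Park, J. and Pham, H. T. (2024), A proof of the Kahn--Kalai conjecture, \textit{J. Amer. Math. Soc.} \textbf{37}.
\item Perkins, W. and Xu, C. (2021), Frozen 1-RSB structure of the symmetric Ising perceptron, \textit{STOC 2021}.
\item Shmalo, Y. (2026), The storage capacity of the Ising perceptron: verification of the outstanding numerical conditions, arXiv:2607.11010.
\item Talagrand, M. (1987), Regularity of Gaussian processes, \textit{Acta Math.} \textbf{159}.
\item Talagrand, M. (2003), \textit{Spin Glasses: A Challenge for Mathematicians}, Springer.
\item Turner, P., Meka, R. and Rigollet, P. (2020), Balancing Gaussian vectors in high dimension, \textit{COLT 2020}.
\item Vershynin, R. (2018), \textit{High-Dimensional Probability}, Cambridge University Press.
\end{list}

\end{document}
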